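\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremIntro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ddc}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
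\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} #2\par}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The numerical criterion for polynomial complex Hessian equations]{The Numerical Criterion for Polynomial Complex Hessian Equations:\\ Convexity of the Sub-Solutions is Necessary and Sufficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which elliptic polynomial complex Hessian equations of Monge--Amp\`ere type on a compact K\"ahler manifold obey a Nakai--Moishezon criterion. The coefficients are arbitrary closed forms, and the equation is assumed neither spectral nor concave. If the sub-solutions form a convex set at each point, then positivity of intersection numbers is equivalent to the existence of a smooth sub-solution, and it yields a unique continuous solution for every positive right-hand side of the correct volume. If this convexity fails at a single point, there are smooth data that satisfy all the numerical conditions and admit a sub-solution, but have no solution, even in the viscosity sense. Convexity is automatic in dimension at most four, and it fails for an explicit equation in every higher dimension.
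\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\textbf{Motivations.}} Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n \geq 2$ with volume form $d\mu = \omega^n/n!$. Let $\gamma = \gamma_0 + \gamma_1 + \cdots + \gamma_n$, where $\gamma_0 = 1$ and $\gamma_k$ is a smooth closed real $(k,k)$-form. Given a class $\alpha \in H^{1,1}(X,\R)$ and a function $f > 0$, we look for $\chi \in \alpha$ such that
\begin{equation}\label{EQ:Equation}
    \sum_{k = 0}^n \gamma_{n - k} \wedge \frac{\chi^k}{k!} = f\,d\mu.
\end{equation}
An obvious necessary condition is
\begin{equation}\label{EQ:Volume}
    \int_X f\,d\mu = \int_X \gamma \wedge e^\alpha.
\end{equation}
Equations of this form are the rank one case of the $Z$-critical equations \cite{DMS}.

When $\gamma = 1$, the theorems of Yau \cite{Yau} and Demailly--P\u{a}un \cite{DP} show that solvability does not depend on $f$ and is decided by the intersection numbers of $\alpha$ with the sub-varieties of $X$. Criteria of this kind were found for the $J$-equation and related equations in \cite{Chen}\cite{Song}\cite{Datar_Pingali}. They are now known for \textit{spectral} equations, where the $\gamma_k$ are multiples of powers of one K\"ahler form, by the work of Chen, Nie and Xu \cite{CNX} and of Fu, Li, D.~Zhang and Z.~Zhang \cite{FLZZ}, combined with the existence theorems of \cite{Lin2}\cite{FM_Spectral}. Outside the spectral case, Fang and Ma \cite{FM_Forms} proved a criterion when the forms $-\gamma_k$ are weakly positive and satisfy a uniform positivity condition.

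Delloque \cite{Delloque} asks for assumptions on $\gamma$ that cover both families and still give a numerical criterion. As a first step, he solves real Hessian equations whose zero locus is elliptic, convex and ``almost spectral''. Fang and Ma \cite[Section 1.6]{FM_Spectral} also ask whether intersection numbers characterise solvability for general form-valued coefficients, and point out that it is not known whether they produce a sub-solution. In this article, we find the exact assumption under which they do characterise solvability of \eqref{EQ:Equation}. It is weaker than convexity of the equation.

\medskip
\paragraph{\textbf{Elliptic forms.}} Let $A$ be a real $(1,1)$-form on $T_xX$. For a complex sub-space $V \subset T_xX$ of dimension $k$, we define $p_V(A) \in \R$ by
$$
(\gamma \wedge e^A)^{(k,k)}\big|_V = p_V(A)\,\frac{\omega^k}{k!}\Big|_V.
$$
In particular $p_{\{0\}} = 1$. With $p = p_{T_xX}$, equation \eqref{EQ:Equation} reads $p(\chi) = f$. We set
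$$
\Omega_x = \{A \mid p_V(A) > 0 \textrm{ for all } V \neq T_xX\}, \qquad \Upsilon_x = \{A \in \Omega_x \mid p(A) > 0\}.
$$
These sets do not depend on $\omega$. A smooth closed form $\chi$ is a \textit{sub-solution} if $\chi(x) \in \Omega_x$ for all $x$, and it is \textit{admissible} if $\chi(x) \in \Upsilon_x$ for all $x$. The first notion is the cone condition of \cite{Song_Weinkove}\cite{FM_Forms}, and $\Omega_x$ plays the role of the set $\Omega_H$ of \cite{Delloque}.

\begin{definition}\label{DEF:Elliptique}
    We say that $\gamma$ is \textit{elliptic} if $p \leq 0$ on $\partial\Omega_x$ for all $x \in X$.
\end{definition}

By Lemma \ref{LEM:Composante}, this means exactly that some connected component of $\{p > 0\}$ is stable under the addition of non-negative forms. This is the positive ray condition of \cite{FM_Garding}\cite{FMW}. When it holds and $f > 0$, the set $H_x = \{A \in \Omega_x \mid p(A) = f(x)\}$ is a closed smooth hypersurface with positive definite normal. We do not assume that it is convex. As in \cite{Delloque}, we use the signed distance to $H_x$ in the direction $\omega$. For a continuous $f \geq 0$, let
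$$
\Upsilon_x^f = \{A \in \Omega_x \mid p(A) > f(x)\}, \qquad F_f(x,A) = \sup\{t \in \R \mid A - t\omega \in \Upsilon_x^f\}.
$$
Fix a smooth $\theta \in \alpha$ and write $\chi_u = \theta + \ddc u$. By a \textit{solution} of \eqref{EQ:Equation} in $\alpha$, we mean a continuous viscosity solution $u$ of $F_f(x,\chi_u) = 0$. If $u$ is $\cC^2$, this means that $\chi_u(x) \in H_x$ for all $x$.

\medskip
\paragraph{\textbf{Main results.}} The first theorem is the numerical criterion.

\begin{theoremIntro}\label{THEI:Critere}
    Assume that $\gamma$ is elliptic and that $\Omega_x$ is convex for all $x \in X$. For a class $\alpha$ with $\int_X \gamma \wedge e^\alpha > 0$, the following are equivalent.
    \begin{enumerate}
        \item For all irreducible analytic sub-sets $Z \subset X$ and all $t \geq 0$, we have $\int_Z \gamma \wedge e^{\alpha + t[\omega]} > 0$.
        \item The class $\alpha$ contains a sub-solution.
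        \item In $\alpha$ and in all nearby classes, \eqref{EQ:Equation} has a solution for every continuous $f > 0$ that satisfies the corresponding condition \eqref{EQ:Volume}.
    \end{enumerate}
    In this case, the solution is unique up to a constant, it is quasi-plurisubharmonic, and \eqref{EQ:Equation} also holds in the sense of Bedford--Taylor.
\end{theoremIntro}

The assumption holds as soon as $\Upsilon_x$ is convex (Corollary \ref{COR:Restriction}). Therefore, Theorem \ref{THEI:Critere} applies to all the ideal G\aa rding operators of \cite{FM_Spectral} of the form \eqref{EQ:Equation}. These include the spectral equations of degree $n$ of \cite{FLZZ}. It also applies whenever $-\gamma_1,\ldots,-\gamma_n$ are weakly positive, by the convexity computation of \cite[Section 4]{FM_Forms}, and no uniform positivity is needed. The second theorem shows that the assumption cannot be weakened, on any manifold and for any $\gamma$.

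\begin{theoremIntro}\label{THEI:Necessite}
    Assume that $\gamma$ is elliptic and that $\Omega_{x_0}$ is not convex for some $x_0 \in X$. Let $\alpha$ be any class that contains an admissible form. Then there is a smooth $f > 0$ satisfying \eqref{EQ:Volume} for which \eqref{EQ:Equation} has no solution in $\alpha$, and not even a viscosity super-solution.
\end{theoremIntro}

Such classes always exist, for instance the large multiples of $[\omega]$, and they satisfy points 1 and 2 of Theorem \ref{THEI:Critere}. Thus, \textit{the numerical criterion is valid for an elliptic form $\gamma$ if and only if all the sets $\Omega_x$ are convex}. The last theorem locates the threshold.

\begin{theoremIntro}\label{THEI:Dimension}
    If $n \leq 4$, the sets $\Omega_x$ are convex for every elliptic $\gamma$.

    Let $n \geq 4$ and let $X = X_1 \times X_2 \times X_3$, with factors of dimensions $3$, $1$ and $n - 4$. Let $\omega_1$ and $\omega_2$ be the pull-backs of K\"ahler forms on $X_1$ and $X_2$. Then
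    \begin{equation}\label{EQ:Exemple}
        \gamma = 1 + 2\omega_1 - \omega_1 \wedge \omega_2 - \frac{7}{6}\omega_1^3 + \frac{1}{2}\omega_1^3 \wedge \omega_2
    \end{equation}
    is elliptic and no $\Upsilon_x$ is convex. If $n \geq 5$, no $\Omega_x$ is convex.
\end{theoremIntro}

So the criterion holds for every elliptic $\gamma$ up to dimension four, where it covers non-convex equations, and it fails on $\mathbb{P}^3 \times \mathbb{P}^1 \times \mathbb{P}^1$ and on tori of dimension five. Non-convex G\aa rding components were already known for polynomials on $\R^n$ \cite{FM_Ideal}.

Two limitations should be stated. We only prove that the solution in Theorem \ref{THEI:Critere} is continuous. For smooth $f$, it is smooth for the equations of \cite{Lin2}\cite{FM_Forms}, by these papers and uniqueness, but we do not know its regularity in general. Moreover, we do not treat the equations with $\gamma_0 = 0$.

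Without convexity of $H_x$, the continuity method is not available. Viscosity theory solves $F_f = c$ for some constant $c$, and the real question is whether \eqref{EQ:Volume} forces $c = 0$. The answer depends on the mass that $p(\chi_u)$ can put on the set where $\chi_u$ is infinite, and the sign of this mass is governed by the shape of $\Omega_x$. In Section \ref{SEC:Geometrie}, we study these sets. In Section \ref{SEC:Estimees}, we turn viscosity inequalities into integral ones. For super-solutions, we use an envelope as in \cite{GLZ} and the penalisation of Berman \cite{Berman}, together with a $\cC^2$ estimate for non-spectral operators. Section \ref{SEC:Existence} proves existence and uniqueness. In Section \ref{SEC:Critere}, we construct sub-solutions. We use the duality argument of Lamari, Chiose and Popovici \cite{Lamari}\cite{Chiose}\cite{Popovici}, of which a spectral version appears in \cite{FLZZ}, and the gluing methods of \cite{DP}\cite{BK}\cite{Chen}. Theorem \ref{THEI:Necessite} is proved in Section \ref{SEC:Necessite} by building a corner of negative mass. This was inspired by the singular solutions of the special Lagrangian equation of Mooney and Savin \cite{Mooney_Savin}.

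\section{Convex geometry}\label{SEC:Geometrie}

In this section, $W$ is a Hermitian vector space of dimension $n \geq 1$ with fundamental form $\omega$, and $\gamma = 1 + \gamma_1 + \cdots + \gamma_n$ is a constant form on $W$. We identify the space $\cH(W)$ of real $(1,1)$-forms with the Hermitian matrices and denote by $|A|$ the operator norm. For $V \subset W$, the sets $\Omega_V,\Upsilon_V \subset \cH(V)$ are those associated with $\gamma|_V$, and we drop the index when $V = W$. Direct sums are orthogonal.

\subsection{The sets \texorpdfstring{$\Omega$ and $\Upsilon$}{Omega and Upsilon}}

For a unit covector $\xi \in V^*$, the square of $i\xi \wedge \bar\xi$ vanishes, so
\begin{equation}\label{EQ:Rang 1}
    p_V(A + t\,i\xi \wedge \bar\xi) = p_V(A) + t\,p_{\ker\xi}(A).
\end{equation}
By iteration,
\begin{equation}\label{EQ:Taylor}
    p_V(A + t\omega) = \sum_U t^{\dim V - \dim U}p_U(A),
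\end{equation}
where $U$ runs over the coordinate sub-spaces of an orthonormal basis of $V$.

We call a set $\cD \subset \cH(W)$ \textit{monotone} if $A \in \cD$ and $B \geq A$ imply $B \in \cD$. An open monotone set is connected and contains $\overline{\cD} + \eps\omega$ for all $\eps > 0$. The sets $\Omega$ and $\Upsilon$ are open, and monotone by \eqref{EQ:Rang 1}. They contain all $A \geq C\omega$, where $C$ only depends on $n$ and $|\gamma|$. By considering lines, we see that $A > -\gamma_1$ on $\Upsilon$, and also on $\Omega$ if $n \geq 2$. By \eqref{EQ:Taylor},
\begin{equation}\label{EQ:Minoration}
    p_V(A + t\omega) \geq t^{\dim V} \quad \textrm{for all } A \in \overline{\Upsilon_V} \textrm{ and } t \geq 0.
\end{equation}
Ellipticity says that any $A \in \overline{\Omega}$ with $p(A) > 0$ lies in $\Upsilon$. It implies that $p = 0$ on $\partial\Upsilon$, so $\Upsilon$ is a connected component of $\{p > 0\}$. The converse is also true.

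\begin{lemma}\label{LEM:Composante}
    Let $\cC \subset \cH(W)$ be a non-empty open monotone set with $p > 0$ on $\cC$ and $p \leq 0$ on $\partial\cC$. Then $\cC = \Upsilon$ and $\gamma$ is elliptic.
\end{lemma}
\begin{proof}
If $p_V \geq 0$ on $\cC$, letting $t \to +\infty$ in \eqref{EQ:Rang 1} gives $p_U \geq 0$ on $\cC$ for all hyperplanes $U \subset V$. Thus all the $p_V$ are non-negative on $\cC$. They are positive by \eqref{EQ:Taylor} because $\cC$ is open. So $\cC$ is an open and closed sub-set of the connected set $\Upsilon$. Finally, if $A \in \overline{\Omega}$ and $p(A) > 0$, then $A + \eps\omega \in \Upsilon$ for all $\eps > 0$ by \eqref{EQ:Taylor}. Hence $A \in \overline{\cC}\backslash\partial\cC = \Upsilon$.
\end{proof}

If $\gamma$ is elliptic and $f \geq 0$, then $\gamma - f\omega^n/n!$ is elliptic, with the same set $\Omega$ and with admissible set $\Upsilon^f$. Let $p'(A) = \frac{d}{dt}\big|_{t = 0}p(A + t\omega)$. By \eqref{EQ:Taylor}, $t \mapsto p(A + t\omega)$ is increasing and convex on $\R_+$ when $A \in \overline{\Omega}$. If moreover $p(A) > f$, then $A \in \Upsilon^f$, and $A - F_f(A)\omega$ is a point of $\overline{\Omega}$ where $p = f$. We deduce that
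\begin{equation}\label{EQ:Distance}
    p(A) - f \leq F_f(A)^+\,p'(A) \quad \textrm{for all } A \in \overline{\Omega}.
\end{equation}

\subsection{Behaviour at infinity}

In this sub-section, $\gamma$ is elliptic.

\begin{lemma}\label{LEM:Extension}
    Let $V \subset W$ and $A \in \cH(V)$. Assume that $|\gamma|,|A| \leq M$ and that $p_V(A + s\omega) \geq c > 0$ for all $s \geq 0$. Then $A \oplus \Lambda\omega \in \Upsilon$ for all $\Lambda \geq \Lambda_0(n,M,c)$.
\end{lemma}
\begin{proof}
There is $s_0 = s_0(n,M)$ such that $(A + s_0\omega) \oplus \Lambda\omega \in \Upsilon$ for $\Lambda \geq s_0$. Let $l$ be the codimension of $V$. Uniformly for $0 \leq s \leq s_0$,
$$
p((A + s\omega) \oplus \Lambda\omega) = \Lambda^lp_V(A + s\omega) + \mathrm{O}(\Lambda^{l - 1}).
$$
This is positive for large $\Lambda$, so the whole segment lies in the component $\Upsilon$.
\end{proof}

\begin{corollary}\label{COR:Restriction}
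    \begin{enumerate}
        \item For all $V \subset W$, $\gamma|_V$ is elliptic.
        \item If $A \in \cH(W)$ satisfies $A|_V \in \Upsilon_V$ and $N \geq 0$ has kernel $V$, then $A + tN \in \Upsilon$ for large $t$, locally uniformly in the data.
        \item $\Omega$ is convex if and only if $\Upsilon_V$ is convex for all $V \neq W$. This holds if $\Upsilon$ is convex.
    \end{enumerate}
\end{corollary}
\begin{proof}
If $A \in \overline{\Omega_V}$ and $p_V(A) > 0$, Lemma \ref{LEM:Extension} applies by \eqref{EQ:Taylor}, and restricting to $V$ gives $A \in \Upsilon_V$. This is point 1. For point 2, fix a small $\eps > 0$ and a large $\Lambda$, and notice that $A + tN \geq (A|_V - \eps\omega) \oplus \Lambda\omega$ for large $t$. For point 3, $\Omega$ is the intersection of the pre-images of the $\Upsilon_V$ with $V \neq W$. Conversely, each such $\Upsilon_V$ is the image of both $\Omega$ and $\Upsilon$ by restriction, by point 2.
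\end{proof}

The next lemma says that $\Omega$ and $\Upsilon$ are asymptotic to each other, and that large eigenvalues can be truncated.

\begin{lemma}\label{LEM:Troncature}
    Let $n \geq 2$, $0 < \eps \leq 1$ and $|\gamma| \leq M$. There is $R = R(n,M,\eps)$ with the following property. If $A \in \overline{\Omega}$ and $|A| > R$, there is $B \in \Upsilon$ with $|B| \leq R$ and $B \leq A + \eps\omega$.
\end{lemma}
\begin{proof}
We may assume that $A \geq -M\omega$. Set $M_0 = M$, $M_{j + 1} = M_j + 1 + \Lambda_0(n,M_j + 1,\eps^n)$ and $R = M_{n + 1}$. One of the $n + 1$ intervals $]M_j,M_{j + 1}]$, $0 \leq j \leq n$, contains no eigenvalue of $A$. Let $V$ be the sum of the eigenspaces with eigenvalue at most $M_j$. Since $|A| > R$, we have $V \neq W$, so $A|_V \in \overline{\Upsilon_V}$. By \eqref{EQ:Minoration} and Lemma \ref{LEM:Extension}, $B = (A|_V + \eps\omega) \oplus M_{j + 1}\omega$ works.
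\end{proof}

\begin{lemma}\label{LEM:Pull-back}
    Let $\iota : \tilde{W} \to W$ be a linear map with image $V$. Then $\iota^*\gamma$ is elliptic and its admissible set is $\{A \mid A > \iota^*B \textrm{ for some } B \in \Upsilon_V\}$. In particular, this set is convex if $\Upsilon_V$ is.
\end{lemma}
\begin{proof}
Let $\cC$ be this open monotone set, $K = \ker\iota$, and $\tilde{p}$ the polynomial of $\iota^*\gamma$. When $A|_K > 0$, the Schur complement $A/K \in \cH(V)$ is the largest $B$ with $\iota^*B \leq A$. Thus $A \in \cC$ if and only if $A|_K > 0$ and $A/K \in \Upsilon_V$. By splitting $\tilde{W}$ into $K$ and its $A$-orthogonal, we get
$$
\tilde{p}(A) = c\det(A|_K)\,p_V(A/K)
$$
for a constant $c > 0$. So $\tilde{p} > 0$ on $\cC$. Let $A_j \in \cC$ tend to $A \in \partial\cC$. The $A_j/K$ are bounded from below by $-\gamma_1$, and from above by the restriction of $A_j$ to a complement of $K$. Either $\det(A|_K) = 0$ or $A/K \in \partial\Upsilon_V$, and in both cases $\tilde{p}(A) = 0$. We conclude by Lemma \ref{LEM:Composante}.
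\end{proof}

\subsection{Proof of Theorem \ref{THEI:Dimension}}

By Corollary \ref{COR:Restriction} and Lemma \ref{LEM:Pull-back}, the theorem follows from the next two propositions. The spectral case of the first one is contained in \cite{Lin1}.

\begin{proposition}
    If $n \leq 3$ and $\gamma$ is elliptic, then $\Upsilon$ is convex.
\end{proposition}
\begin{proof}
By pulling back and restricting, we may assume that $n = 3$. Replacing $\gamma$ by $\gamma \wedge e^{-\gamma_1}$ translates all the sets, so we may assume that $\gamma_1 = 0$. Then, for a Hermitian matrix $C$ and a real number $c$,
$$
p(A) = \det A - \tr(CA) - c, \qquad \Omega = \{A > 0 \mid \operatorname{adj}(A) > C\}.
$$
Ellipticity of the restrictions to planes, at $A = 0$, gives $C \geq 0$. After a linear change of coordinates, $C$ is diagonal with entries $c_1 \geq c_2 \geq c_3$ in $\{0,1\}$.

Assume that $c_3 = 0$. Then $\diag(\eps,\eps,c_1/\eps) \in \partial\Omega$, and letting $\eps \to 0$ gives $c \geq 0$. On $\{A > 0\}$, the function $A_{j\bar{j}}/\det A$ is the inverse of the determinant of a Schur complement, so it is convex and non-increasing. The same holds for $1/\det A$. By Lemma \ref{LEM:Composante}, $\Upsilon$ is the convex set $\{A > 0 \mid (\tr(CA) + c)/\det A < 1\}$.

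Assume that $C = \Id$. Then $\Id \in \partial\Omega$, so $c \geq -2$. With $a = \lambda_1 - 1$ and $b = \lambda_2 - 1$, the function
$$
g = \frac{\lambda_1 + \lambda_2 + c}{\lambda_1\lambda_2 - 1} = \left(1 + \frac{ab}{a + b}\right)^{-1} + \frac{c + 2}{\lambda_1\lambda_2 - 1}
$$
is convex on $S = \{\lambda_1 > 0, \lambda_1\lambda_2 > 1\}$, because $a + b > 0$ there and $ab/(a + b)$ and $\ln(\lambda_1\lambda_2 - 1)$ are concave. It also satisfies $\lambda_1g \geq 1$ and $\lambda_2g \geq 1$. So $A \in \Upsilon$ if and only if its eigenvalues lie in the convex symmetric set $\{(\lambda_1,\lambda_2) \in S, \lambda_3 > g\}$. A set of Hermitian matrices defined in this way is convex \cite{Davis}.
\end{proof}

\begin{proposition}
    On $\C^3 \oplus \C$, the form \eqref{EQ:Exemple} is elliptic and $\Upsilon$ is not convex.
\end{proposition}
\begin{proof}
Let $\sigma_k$ be the elementary symmetric functions of the eigenvalues on $(\C^3,\omega_1)$. On the monotone set $S = \{\sigma_1 > 0, \sigma_2 > 3\}$, let $R = (\sigma_3 - 1)/(\sigma_2 - 3)$. With $s = \lambda_1 + \lambda_2$, which is positive on $S$, and $m = \lambda_1\lambda_2$, we have
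$$
(\sigma_2 - 3)^2\frac{\partial R}{\partial\lambda_3} = m^2 + s - 3m \geq 0.
$$
Indeed, this is clear if $m \leq 0$, and otherwise $m^2 + s \geq m^2 + 2\sqrt{m} \geq 3m$. So $R$ is non-decreasing on $S$.

The form $\gamma_q = 1 + 2\omega_1 - \frac{7}{6}\omega_1^3$ on $\C^3$ has polynomial $q = \sigma_3 + 2\sigma_2 - 7 = (\sigma_2 - 3)(R + 2)$. On $\partial S$, we have $\sigma_2 = 3$ and $\sigma_1 > 0$. Hence $\sigma_3 \leq 1$, by the arithmetic-geometric inequality if the eigenvalues are positive, and because $\sigma_3 \leq 0$ otherwise. By Lemma \ref{LEM:Composante}, $\gamma_q$ is elliptic with admissible set $\Upsilon_q = \{A \in S \mid R > -2\}$.

For $A \in \cH(\C^4)$, let $A'$ be its restriction to $\C^3$ and let $\mathcal{U} = \{A \mid A' \in \Upsilon_q\}$. The pull-back of $\gamma_q$ to $\C^4$ is elliptic. Let $p_0$ be its polynomial and $\Upsilon_0$ its admissible set. The function $g_0(A) = p_0(A)/q(A')$ on $\mathcal{U}$ satisfies $g_0(A + t\omega_2) = g_0(A) + t$. By point 2 of Corollary \ref{COR:Restriction}, $\Upsilon_0 = \{g_0 > 0\}$. So all the sets $\{g_0 > t\} = \Upsilon_0 + t\omega_2$ are monotone, and $g_0$ is non-decreasing.

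The polynomial of \eqref{EQ:Exemple} is $p(A) = p_0(A) - (\sigma_2(A') - 3)$. Thus $p/q = g_0 - 1/(R + 2)$ is non-decreasing on $\mathcal{U}$, and $\cC = \{A \in \mathcal{U} \mid p > 0\}$ is open, monotone and contained in $\Upsilon_0$. At a point of $\partial\cC\backslash\mathcal{U}$, we have $p_0 = 0$ and $\sigma_2 \geq 3$, so $p \leq 0$. By Lemma \ref{LEM:Composante}, $\gamma$ is elliptic and $\Upsilon = \cC$. Finally, $x\omega_1 + y\omega_2 \in \Upsilon$ if and only if
$$
x > 1 \quad \textrm{and} \quad y > k(x) = \frac{3(x + 1)}{x^2 + 7x + 7}.
$$
Since $k''(1) = -2/375 < 0$, this set is not convex.
\end{proof}

\section{\textit{A priori} estimates}\label{SEC:Estimees}

In this section and the next one, $\gamma$ is elliptic on $X$, all the $\Omega_x$ are convex and $f \geq 0$ is continuous. We set
$$
\cV(t) = \int_X \gamma \wedge e^{\alpha + t[\omega]}.
$$
If $u$ is continuous and quasi-plurisubharmonic, the top degree part of $\gamma \wedge e^{\chi_u}$ is a signed measure of total mass $\cV(0)$, which we denote by $p(\chi_u)\,d\mu$. It is weakly continuous along uniformly convergent sequences with $\chi_u \geq -C\omega$ \cite{Bedford_Taylor}, and it is given by the pointwise formula if $\chi_u$ is bounded. The same holds for $p'(\chi_u)\,d\mu$, whose mass is $\cV'(0)$.

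We fix finitely many coordinate balls $B_i'' \Subset B_i' \Subset B_i$ such that the $B_i''$ cover $X$. We also fix smooth functions $0 \leq \rho_i \leq 1$ that vanish on $B_i''$ and equal $1$ near $\partial B_i'$. We use the basic theory of viscosity solutions \cite{CIL} and the regularised maximum \cite[Lemma I.5.18]{Demailly}. The complex Hessian of a regularised maximum is at least a convex combination of the Hessians of the active functions.

\subsection{Constraints and sub-solutions}

We call \textit{constraint} a family $\cD$ of non-empty open monotone sets $\cD_x \subset \cH(T_xX)$, uniformly bounded from below, with the following property. In any local trivialisation of $TX$ and for all $\eps > 0$,
\begin{equation}\label{EQ:Continuite}
    \overline{\cD_x} + \eps\omega_y \subset \cD_y \quad \textrm{when $x$ and $y$ are close enough},
\end{equation}
locally uniformly. Let $F_\cD(x,A) = \sup\{t \mid A - t\omega \in \cD_x\}$. This function is continuous, non-decreasing and Lipschitz in $A$. By \eqref{EQ:Continuite}, an inequality $F_\cD(x,A) \geq c$ or $F_\cD(x,A) \leq c$ with bounded $c$ persists at nearby points up to a small error, \textit{uniformly in $A$}.

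Let $\Sigma_x$ be the set of $P \geq 0$ of trace $1$, and write $\scal{P}{A} = \tr(PA)$. If the $\cD_x$ are convex, $F_\cD$ is concave in $A$ and
$$
F_\cD(x,A) = \inf_{P \in \Sigma_x} \big(\scal{P}{A} - h(x,P)\big), \qquad h(x,P) = \inf_{A \in \cD_x} \scal{P}{A}.
$$
The function $h$ is concave and homogeneous of degree one in $P \geq 0$.

\begin{lemma}\label{LEM:Contraintes}
    The families $\Omega$ and $\Upsilon^f$ are constraints. For each of them, $h$ is locally on $X$ a uniform limit on $\Sigma$ of minima of finitely many linear functions of $P$.
\end{lemma}
\begin{proof}
Let $\cD$ be one of these families and $A \in \overline{\cD_x}$. By Lemma \ref{LEM:Troncature}, $A + \eps\omega \geq B$ for some $B \in \cD_x$ whose norm is bounded in terms of $\eps$. By \eqref{EQ:Minoration}, the polynomials that define $\cD_x$ are at least $\eps^n$ at $B + \eps\omega$. So they stay positive when $x$ moves a little, which gives \eqref{EQ:Continuite}. The same argument shows that, up to $\eps$, the infimum defining $h(x,\cdot)$ can be taken over a bounded set, hence over a finite set. By \eqref{EQ:Continuite}, this finite set also works at nearby points.
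\end{proof}

\begin{lemma}\label{LEM:Lissage}
    Let $\cD$ be a convex constraint and $u$ a continuous function with $F_\cD(\chi_u) \geq c$ in the viscosity sense. For all $\eta > 0$, there is a smooth $\psi$ with $|\psi - u| \leq \eta$ and $F_\cD(\chi_\psi) \geq c - \eta$.
\end{lemma}
\begin{proof}
In each chart, let $u^\kappa(z) = \sup_y (u(y) - |z - y|^2/\kappa)$. This function is semi-convex and tends uniformly to $u$ when $\kappa \to 0$. Its second order jet at almost every $z$ is a super-jet of $u$ at a nearby point. By \eqref{EQ:Continuite}, $F_\cD(\chi_{u^\kappa}) \geq c - \mathrm{o}(1)$ almost everywhere. The singular part of its Hessian is non-negative. By convexity, monotonicity and \eqref{EQ:Continuite}, the mollifications of $u^\kappa$ satisfy the same inequality everywhere. We get smooth functions $u_i$ near $\overline{B_i'}$, as close to $u$ as we wish. A regularised maximum of the $u_i - a\rho_i$, with $a > 0$ small, is the required function.
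\end{proof}

\begin{proposition}\label{PRO:Sous-solution}
    If $u$ is continuous and $F_f(\chi_u) \geq 0$ in the viscosity sense, then $p(\chi_u)\,d\mu \geq f\,d\mu$ as measures. In particular, $\cV(0) \geq \int_X f\,d\mu$.
\end{proposition}
\begin{proof}
The function $u$ is quasi-plurisubharmonic because $\Upsilon^f$ is bounded from below. We work in a chart and fix $\eta > 0$. For small $\kappa$, the pointwise Hessian of $u^\kappa$ satisfies $\chi_{u^\kappa} + \frac{\eta}{2}\omega \in \Upsilon^f$ almost everywhere. Since $\Omega$ is convex, the mollifications $u_j$ of $u^\kappa$ satisfy $\chi_{u_j} + \eta\omega \in \Omega$. By Lemma \ref{LEM:Troncature}, $p(\chi_{u_j} + 2\eta\omega) \geq -C$ with $C$ independent of $j$. The Hessians of the $u_j$ converge almost everywhere to the pointwise Hessian of $u^\kappa$. By Fatou's lemma and weak continuity, $p(\chi_{u^\kappa} + 2\eta\omega)\,d\mu \geq f\,d\mu$. We let $\kappa \to 0$ and then $\eta \to 0$.
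\end{proof}

\subsection{\texorpdfstring{$\cC^0$}{C0} estimates}

We use the Alexandroff--Bakelman--Pucci argument of \cite{Blocki}\cite{Szekelyhidi}. It matters that the constant below does not depend on the derivatives of $\psi$.

\begin{lemma}\label{LEM:ABP}
    Let $0 < \eps,\eta \leq 1$. Let $\psi$ be smooth with $F_\Omega(\chi_\psi) \geq 3\eps$, and let $u$ be continuous. Assume that $F_f(\chi_u) \leq \eps$ in the viscosity sense on
    $$
    U = \{u - \psi < \min(u - \psi) + \eta\}.
    $$
    Then $\mu(U) \geq c$, where $c > 0$ only depends on $X$, $\omega$, $\gamma$, $f$, $\eps$ and $\eta$.
\end{lemma}
\begin{proof}
Take a coordinate ball $\{|z| \leq 1\}$ centred at a minimum point of $u - \psi$. Choose $0 < a \leq \eta$ with $a\,\ddc|z|^2 \leq \eps\omega$ and let $g = u - \psi - \min(u - \psi) + a|z|^2$. Then $g(0) = 0$ and $g \geq a|z|^2$.

Assume that $\varphi$ touches $g$ from below at a point where $g < \eta$, and that $D^2\varphi \geq 0$ at this point. Then $A = \chi_\psi + \ddc(\varphi - a|z|^2)$ satisfies $A - 2\eps\omega \in \overline{\Omega}$ and $A - \eps\omega \notin \Upsilon^f$. By Lemma \ref{LEM:Troncature} applied to $\gamma - f\,d\mu$, $A$ is bounded. Since $\chi_\psi \geq -C\omega$, we get $D^2\varphi \leq C_1$.

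The inf-convolution $g_\kappa$ of $g$ is semi-concave and has the same property. For small $\kappa$ and $|q| \leq a/4$, the function $g_\kappa(z) - q \cdot z$ reaches its minimum at a point where $|z| \leq 1/2$ and $g_\kappa \leq a/8$. Let $K$ be the set of these points. The gradient of $g_\kappa$ is Lipschitz on $K$, its image contains the ball of radius $a/4$, and $0 \leq D^2g_\kappa \leq C_1$ almost everywhere on $K$. The area formula bounds the volume of $K$ from below, and $K \subset U$ for small $\kappa$.
\end{proof}

\subsection{\texorpdfstring{$\cC^2$}{C2} estimates}

In this sub-section, $\cD$ is either $\Omega$ or $\Upsilon$. We assume that it is convex and that $\theta(x) \in \cD_x$ for all $x$. We first replace $F_\cD$ by a smooth operator. Let $0 < \eta < \min F_\cD(\theta)$.

A minimum of finitely many linear functions $l_j$ is the uniform limit of the smooth concave functions $-s\ln\sum_j e^{-l_j/s}$ when $s \to 0$. By Lemma \ref{LEM:Contraintes} and a partition of unity, there is a function $h_1$ on $\Sigma$, smooth up to the boundary and concave in $P$, with $h \leq h_1 \leq h + \eta/2$. We extend it homogeneously in $P$ and set
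\begin{equation}\label{EQ:Phi}
    \Phi(x,A) = \min_{P \in \Sigma_x} \left(\scal{P}{A} - h_1(x,P) - \frac{\eta}{2}(\det P)^{1/n}\right).
\end{equation}
Then $F_\cD - \eta \leq \Phi \leq F_\cD$ and $\Phi$ is concave in $A$. On $\Sigma_x$, the function $\det^{1/n}$ has negative definite Hessian in the interior and infinite inward slope at the boundary. So the minimiser $P$ is unique and positive definite. By the implicit function theorem, $\Phi$ is smooth and $\nabla_A\Phi = P$.

\begin{proposition}[$\cC^2$ estimates]\label{PRO:Estimees C2}
    For all $M > 0$, there are constants $\beta_0$ and $C$ with the following property. If $\beta \geq \beta_0$ and $v$ is smooth with $|v| \leq M$ and $\chi_v \leq M\omega$, then
    \begin{equation}\label{EQ:Penalisation}
        \Phi(x,\chi_w) = e^{\beta(w - v)}
    \end{equation}
    has a smooth solution, which satisfies $|w| + |\chi_w| \leq C$ and $w \leq v + C/\beta$.
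\end{proposition}
\begin{proof}
We first prove the estimates for any smooth solution. Write $\chi = \chi_w$ and $\kappa = \min\Phi(\theta) > 0$. The constants do not depend on $\beta \geq 1$.

\step{1}{Bounding $w$.}
At a maximum of $w - v$, we have $\chi \leq M\omega$, so $w \leq v + C/\beta$ on $X$. At a minimum of $w$, we have $e^{\beta(w - v)} \geq \kappa$. Thus $|w| \leq K$ for a constant $K$. Since $\Phi(\chi) > 0$, $\chi$ is bounded from below, and it remains to bound its largest eigenvalue $\lambda_1$.

\step{2}{A differential inequality.}
Fix $x_0$ and normal coordinates in which $\chi(x_0)$ is diagonal with $\chi_{1\bar{1}} = \lambda = \lambda_1(x_0) > 0$. Write the minimiser in \eqref{EQ:Phi} at $(x_0,\chi)$ as $P = \sum_a Y_a \otimes \overline{Y_a}$, where $Y_1,\ldots,Y_n$ is a basis of constant $(1,0)$-vectors. Let $L = \sum_a Y_a\overline{Y_a}$ and $s_a = -Y_a\ln\chi_{1\bar{1}}(x_0)$. Instead of differentiating the equation, we move the competitor $P$ in \eqref{EQ:Phi} together with the point, as in the theory of controlled diffusions \cite{Krylov}. For small $t \in \C$, let
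$$
x_t = te_1, \qquad Y_a(t) = Y_a + ts_ae_1, \qquad P_t = \sum_a Y_a(t) \otimes \overline{Y_a(t)}.
$$
Traces and determinants of $P_t$ are taken with respect to $\omega(x_t)$. By \eqref{EQ:Phi} and \eqref{EQ:Penalisation},
\begin{equation}\label{EQ:Competiteur}
    \scal{P_t}{\chi(x_t)} \geq h_1(x_t,P_t) + \frac{\eta}{2}(\det P_t)^{1/n} + \tr(P_t)\,e^{\beta(w - v)(x_t)},
\end{equation}
with equality at $t = 0$. We apply $\partial_t\partial_{\bar{t}}$ at $t = 0$. Since $\chi$ is closed, $\chi_{j\bar{1},1} = \chi_{1\bar{1},j}$ and $\chi_{j\bar{k},1\bar{1}} = \chi_{1\bar{1},j\bar{k}}$. So the left-hand side gives
$$
L\chi_{1\bar{1}} + 2\operatorname{Re}\sum_a \overline{s_a}\,Y_a\chi_{1\bar{1}} + \lambda|s|^2 = L\chi_{1\bar{1}} - \lambda|s|^2 = \lambda\,L\ln\chi_{1\bar{1}}.
$$
The first term on the right-hand side gives at least $-C(1 + |s|^2)$. The $Y_a(t)$ are holomorphic in $t$ and the coordinates are normal. Hence $\partial_t\partial_{\bar{t}}\ln\det P_t \geq -C$ and $\partial_t\partial_{\bar{t}}\ln\tr P_t \geq -C$, with $C$ independent of $s$. So the second term gives at least $-C$, and the third one at least $\Phi(\chi)(\beta(\lambda - M) - C)$. If $\lambda$ is large enough, we obtain
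\begin{equation}\label{EQ:Inegalite differentielle}
    L\ln\chi_{1\bar{1}} \geq -C - \frac{C}{\lambda}|s|^2 + \frac{\beta}{2}\Phi(\chi).
\end{equation}

\step{3}{Bounding $\lambda_1$.}
Let $\psi(w) = e^{-b(w - K)}$ with $b > 0$ to be chosen. For $|w| \leq K$, we have $b \leq -\psi' \leq be^{2bK}$ and $\psi'' \geq e^{-2bK}(\psi')^2$. Let $x_0$ be a maximum point of $\lambda_1e^{\psi(w)}$, and assume that $\lambda$ is large there. Then $\ln(\chi_{1\bar{1}}/\omega_{1\bar{1}}) + \psi(w)$ has a local maximum at $x_0$, so $s_a = \psi'Y_aw$. By concavity of $\Phi$, $Lw = \scal{P}{\chi - \theta} \leq \Phi(\chi) - \kappa$. With \eqref{EQ:Inegalite differentielle}, we get
$$
0 \geq -C_1 + \kappa|\psi'| + \left(\frac{\beta}{2} - |\psi'|\right)\Phi(\chi) + \left(e^{-2bK} - \frac{C}{\lambda}\right)|s|^2,
$$
where $C_1$ does not depend on $b$. We choose $b = (C_1 + 1)/\kappa$ and $\beta_0 \geq 2be^{2bK}$. Then $\lambda \leq Ce^{2bK}$, which bounds $\lambda_1$ on $X$.

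\step{4}{Existence.}
We join $v$ by a segment to $v_0 = -\beta^{-1}\ln\Phi(\theta)$, for which $w = 0$ is a solution. Up to increasing $M$, the estimates hold along the segment. The linearised operator $L - \beta\Phi(\chi)$ is invertible. The operator $\Phi$ is smooth, concave, and uniformly elliptic on bounded sets. So the bounds on $w$ and $\chi_w$ give a $\cC^{2,a}$ bound for some $a > 0$ by the complex Evans--Krylov theorem \cite[Theorem 1.2]{TWWY}. Schauder estimates and the continuity method conclude the proof.
\end{proof}

\begin{proposition}\label{PRO:Sur-solution}
    Let $u$ be continuous with $F_f(\chi_u) \leq 0$ in the viscosity sense. For all $\eta > 0$, there is a continuous $w$ such that $\chi_w$ is bounded and, almost everywhere,
    \begin{equation}\label{EQ:Enveloppe}
        \chi_w \in \overline{\cD}, \qquad p(\chi_w) \leq f + \eta\,p'(\chi_w).
    \end{equation}
    In particular, $\cV(0) \leq \int_X f\,d\mu$.
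\end{proposition}
\begin{proof}
We may assume that $\eta$ is small. Let $u_i$ be an inf-convolution of $u$ near $\overline{B_i'}$, and let $v = \min_i (u_i + a\rho_i)$. If $a$ is small and the $u_i$ are close enough to $u$, then $v$ is semi-concave on $X$, and \eqref{EQ:Continuite} gives $F_f(\chi_v) \leq \eta$ in the viscosity sense. Since $v$ is Lipschitz and semi-concave, mollification and a partition of unity give smooth functions $v_j \to v$ with $|v_j| \leq M$ and $\chi_{v_j} \leq M\omega$.

Let $w_j$ solve \eqref{EQ:Penalisation} for $v_j$ and $\beta = j$. By Proposition \ref{PRO:Estimees C2}, a sub-sequence converges to a function $w \leq v$, uniformly and weakly in all the spaces $W^{2,q}$. The form $\chi_w$ is bounded, and it lies in $\overline{\cD}$ by convexity.

On compact sub-sets of $\{w < v\}$, we have $F_f(\chi_{w_j}) \leq F_\cD(\chi_{w_j}) \leq \eta + \mathrm{o}(1)$. By \eqref{EQ:Distance} and weak continuity, \eqref{EQ:Enveloppe} holds on this open set. At almost every point of $\{w = v\}$, the function $w$ has a second order Taylor expansion and touches $v$ from below. So $F_f(\chi_w) \leq \eta$ there, and \eqref{EQ:Distance} gives \eqref{EQ:Enveloppe} again. Finally, we integrate and let $\eta \to 0$.
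\end{proof}

\section{Existence and uniqueness of solutions}\label{SEC:Existence}

\begin{theorem}\label{THE:Existence}
    Assume that $\theta$ is a sub-solution and that $f > 0$ is continuous and satisfies \eqref{EQ:Volume}. Then \eqref{EQ:Equation} has a solution, unique up to a constant, and $p(\chi_u)\,d\mu = f\,d\mu$ as measures.
\end{theorem}

The last statement holds for any solution, by Proposition \ref{PRO:Sous-solution} and because both measures have the same mass.

\subsection{Uniqueness}

Let $\cK_x$ be the convex hull of $\Upsilon_x^f$. This is a convex constraint contained in $\Omega$. Let $T(A) = C + \tr A$, with $C$ so large that $T(A) \geq 1 + |A|$ on $\Omega$. On $\Upsilon^f$, inequality \eqref{EQ:Distance} with $0$ in place of $f$ gives $F_\Omega \geq p/p' \geq cT^{1 - n}$ for some $c > 0$. Since $F_\Omega$ is concave and $T^{1 - n}$ is convex, $F_\Omega \geq cT^{1 - n}$ on $\cK$. By \eqref{EQ:Minoration}, with $m = (n - 1)^2$,
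\begin{equation}\label{EQ:Ellipticite K}
    p_V(A) \geq c^{n - 1}T(A)^{-m} \quad \textrm{for all $A \in \cK$ and all hyperplanes $V$}.
\end{equation}

Let $u_0$ and $u_1$ be solutions. By Lemma \ref{LEM:Lissage}, they are uniform limits of smooth functions $u_{k,j}$ such that $\chi_{k,j} = \chi_{u_{k,j}} + \omega/j \in \cK$. Let $\varphi_j = u_{1,j} - u_{0,j}$ and $\chi_{t,j} = (1 - t)\chi_{0,j} + t\chi_{1,j}$. By Stokes' theorem and weak continuity,
$$
\int_0^1\!\!\int_X i\partial\varphi_j \wedge \bar\partial\varphi_j \wedge \gamma \wedge e^{\chi_{t,j}}\,dt = \int_X \varphi_j\big(p(\chi_{0,j}) - p(\chi_{1,j})\big)\,d\mu \longrightarrow 0.
$$
By \eqref{EQ:Rang 1} and \eqref{EQ:Ellipticite K}, $\int_X |\partial\varphi_j|^2T_j^{-m}\,d\mu \to 0$, where $T_j = T(\chi_{0,j}) + T(\chi_{1,j})$ has bounded integral. By H\"older's inequality, $\partial\varphi_j \to 0$ in measure. Moreover, $\partial\varphi_j$ is bounded in $L^2$ because the $u_{k,j}$ are uniformly bounded and uniformly quasi-plurisubharmonic. So $\partial\varphi_j \to 0$ in $L^1$, and $u_1 - u_0$ is constant.

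\subsection{Existence}

\step{1}{A perturbed equation.}
For $\delta > 0$, consider
\begin{equation}\label{EQ:Actualisee}
    F_f(x,\chi_u) = \delta u.
\end{equation}
It satisfies the comparison principle. Indeed, let $u$ be an upper semi-continuous viscosity sub-solution and $v$ a lower semi-continuous super-solution. In a chart centred at a maximum point of $u - v$, we maximise $u(z) - v(y) - |z - y|^2/\kappa - a|z|^2$. When $\kappa \to 0$, the theorem on sums \cite[Theorem 3.2]{CIL} and \eqref{EQ:Continuite} give $\delta\max(u - v) \leq Ca$. Then we let $a \to 0$. The constants $\pm C/\delta$ are barriers, so Perron's method gives a continuous solution $u_\delta$ of \eqref{EQ:Actualisee} with $|\delta u_\delta| \leq C$. In particular, $\chi_{u_\delta} \geq -C\omega$ uniformly in $\delta$.

\step{2}{The function $u_\delta$ vanishes somewhere.}
Since $\theta$ is a sub-solution, $\cV' > 0$ on $[-c_0,+\infty[$ for some $c_0 > 0$. If $\delta u_\delta \geq c$ with $0 < c \leq c_0$, Proposition \ref{PRO:Sous-solution} applied to $\theta - c\omega$ gives $\cV(-c) \geq \cV(0)$. If $\delta u_\delta \leq -c < 0$, Proposition \ref{PRO:Sur-solution} applied to $\theta + c\omega$ and $\cD = \Omega$ gives $\cV(c) \leq \cV(0)$. Both are impossible, so $\min u_\delta \leq 0 \leq \max u_\delta$.

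\step{3}{A uniform bound.}
Let $0 < \eps \leq 1$ satisfy $F_\Omega(\theta) \geq 3\eps$, and let $\delta \leq \eps$. On $U = \{u_\delta < \min u_\delta + 1\}$, we have $\delta u_\delta \leq \eps$. Lemma \ref{LEM:ABP} with $\psi = 0$ gives $\mu(U) \geq c$. Since $\chi_{u_\delta} \geq -C\omega$, the integral of $\max u_\delta - u_\delta$ is bounded. So the oscillation of $u_\delta$ is bounded, and $|u_\delta| \leq C_1$ by Step 2.

\step{4}{Uniform convergence.}
Along a sequence $\delta \to 0$, the $u_\delta$ converge in $L^1$. Fix $0 < s < 1$ and let $\delta,\delta'$ be small in terms of $s$. By convexity of $\Omega$, the function $(1 - s)(u_{\delta'} + C_1)$ satisfies $F_\Omega \geq 2s\eps$ in the viscosity sense. By Lemma \ref{LEM:Lissage}, it is a uniform limit of smooth functions $\psi$ with $F_\Omega(\chi_\psi) \geq s\eps$. Moreover, $F_f(\chi_{u_\delta}) \leq s\eps/3$. By Lemma \ref{LEM:ABP} with $\eta = s$,
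$$
\max(\psi - u_\delta - C_1) \leq s + C_s\int_X (\psi - u_\delta - C_1)^+\,d\mu,
$$
where $C_s$ does not depend on $\psi$, $\delta$ or $\delta'$. Since $u_{\delta'} + C_1 \geq 0$, passing to the limit in $\psi$ gives
$$
\max(u_{\delta'} - u_\delta) \leq (2C_1 + 1)s + C_s\|u_\delta - u_{\delta'}\|_{L^1}.
$$
So the sequence converges uniformly. Its limit is a viscosity solution of $F_f(x,\chi_u) = 0$, which proves Theorem \ref{THE:Existence}.

\section{The numerical criterion}\label{SEC:Critere}

\subsection{Construction of a current}

The next two statements will be applied to $X$ and to resolutions of its sub-varieties. Let $(Y,\omega)$ be a compact K\"ahler manifold of pure dimension $k \geq 1$, with a closed elliptic form $\gamma$ and a class $\alpha = [\theta]$. Let $\cD$ be $\Upsilon$, or $\Omega$ if $k \geq 2$, and assume that $\cD$ is convex.

\begin{proposition}\label{PRO:Courant}
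    Assume that $\alpha + t[\omega]$ contains a smooth form with values in $\cD$ for all $t > 0$, and that $\gamma \wedge e^\alpha$ has positive integral on each component of $Y$. Then there are $r > 0$ and a quasi-plurisubharmonic function $\psi$ such that, for all smooth $P \geq 0$,
    \begin{equation}\label{EQ:Courant}
        \int_Y \scal{P}{\chi_\psi}\,d\mu \geq \int_Y \big(h(P) + r\tr P\big)\,d\mu.
    \end{equation}
\end{proposition}
\begin{proof}
We may assume that $Y$ is connected. If $k = 1$, we solve $\chi_\psi + \gamma_1 = r\omega$. Let $k \geq 2$ and choose $r > 0$ such that $\cV(t) \geq r\cV'(t)$ for small $t > 0$. We identify $P$ with the $(k - 1,k - 1)$-form $G$ such that $G \wedge A = \scal{P}{A}\,d\mu$. On the open convex cone of smooth $P > 0$, the functional
$$
\ell(P) = \int_Y \big(\scal{P}{\theta} - h(P) - r\tr P\big)\,d\mu
$$
is continuous, convex and homogeneous.

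\step{1}{If $\partial\bar\partial G = 0$, then $\ell(P) \geq 0$.}
Let $g = \tr P$, fix a small $t > 0$, and let $f = cg$ with $c = \cV(t)/\int_Y g\,d\mu$. By Theorem \ref{THE:Existence}, \eqref{EQ:Equation} has a solution in $\alpha + t[\omega]$. Proposition \ref{PRO:Sur-solution} then gives bounded forms $\chi_\eta$ in this class that satisfy \eqref{EQ:Enveloppe}. Since $p(\chi_\eta)$ and $f$ have the same integral, $p(\chi_\eta) \to f$ in $L^1$ when $\eta \to 0$. By \eqref{EQ:Distance}, $p^+ \leq F_\cD\,p'$ on $\overline{\cD}$. By the Cauchy--Schwarz inequality,
$$
\left(\int_Y \sqrt{g\,p(\chi_\eta)^+}\,d\mu\right)^2 \leq \cV'(t)\int_Y gF_\cD(\chi_\eta)\,d\mu \leq \cV'(t)\int_Y \big(\scal{P}{\chi_\eta} - h(P)\big)\,d\mu.
$$
Since $\partial\bar\partial G = 0$, we may replace $\chi_\eta$ by $\theta + t\omega$ in the last integral. The left-hand side tends to $\cV(t)\int_Y g\,d\mu$. We divide by $\cV'(t)$ and let $t \to 0$.

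\step{2}{Duality.}
The open convex set $\{(P,s) \mid P > 0, s > \ell(P)\}$ does not meet the linear space $\ker(\partial\bar\partial) \times \{0\}$. By the Hahn--Banach theorem, there is a continuous linear form $(P,s) \mapsto S(P) + as$ that is positive on the former and vanishes on the latter. Taking $G = \omega^{k - 1}$ shows that $a > 0$, and we normalise $a = 1$. The operator $\partial\bar\partial$ on $(k - 1,k - 1)$-forms has closed range, so $S = \ddc\psi$ for a distribution $\psi$. The inequality $S + \ell \geq 0$ is \eqref{EQ:Courant}. It implies $\chi_\psi \geq -C\omega$, so $\psi$ is quasi-plurisubharmonic.
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{LEM:Recollement}
    Assume that the conclusion of Proposition \ref{PRO:Courant} holds, and let $E_0 \subset Y$ be a nowhere dense analytic sub-set. There is a nowhere dense analytic sub-set $E \supset E_0$ with the following property. Let $\varphi$ be smooth on a neighbourhood $U$ of $E$, with $\chi_\varphi \in \cD$ on $U\backslash E_0$. Then there is a smooth $\tilde\varphi$ on $Y$, equal to $\varphi$ near $E_0$, with $\chi_{\tilde\varphi} \in \cD$ on $Y\backslash E_0$.
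\end{lemma}
\begin{proof}
We add to $\psi$ a small multiple of a quasi-plurisubharmonic function with logarithmic poles along $E_0$ \cite[Lemma 2.1]{DP}, and we reduce $r$. Then the Lelong numbers of $\psi$ on $E_0$ are at least some $\nu_0 > 0$. Let $0 < \eps \leq \nu_0/4$ be small in terms of $r$ and of an atlas $(B_i)$ of $Y$ as in Section \ref{SEC:Estimees}. Let $E$ be the set where the Lelong number of $\psi$ is at least $\eps$. It is analytic by Siu's theorem \cite{Siu}. Fix neighbourhoods $E \subset U'' \Subset U' \Subset U$. Below, $\delta > 0$ is sufficiently small.

\step{1}{Local regularisation.}
Let $\psi_{i,\delta}$ be the convolution of $\psi$ with a radial mollifier of radius $\delta$ in $B_i$. We apply \eqref{EQ:Courant} to the product of a constant $P$ and of the kernel. Since $h$ is continuous, we get $F_\cD(\chi_{\psi_{i,\delta}}) \geq r/2$ on $\overline{B_i'}$.

Let $m_i(x,\delta)$ be the supremum of $\psi$ on the coordinate ball of centre $x$ and radius $\delta$. For a fixed small $R$, let
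$$
\nu_i(x,\delta) = \frac{m_i(x,R) - m_i(x,\delta)}{\ln(R/\delta)}.
$$
We may treat $\psi$ as plurisubharmonic in $B_i$, because adding $C|z|^2$ only creates errors that vanish with $\delta$. Then $m_i$ is convex in $\ln\delta$. The function $\nu_i$ is continuous in $x$ and decreases to the Lelong number when $\delta \to 0$. By convexity and Harnack's inequality, we have for $a > 1$
\begin{equation}\label{EQ:BK}
    0 \leq m_i(x,\delta) - m_i(x,\delta/a) \leq \nu_i(x,\delta)\ln a, \qquad 0 \leq m_i(x,\delta) - \psi_{i,\delta}(x) \leq C\nu_i(x,\delta),
\end{equation}
see \cite{BK}. We deduce three facts.
\begin{enumerate}
    \item On $\overline{B_i'}\backslash U''$, we have $\nu_i < \eps$ by compactness, hence $\psi_{i,\delta} \geq 2\eps\ln\delta$.
    \item On $\overline{B_i'} \cap E_0$, we have $\psi_{i,\delta} \leq 4\eps\ln\delta + C$.
    \item If $x \in \overline{B_i'} \cap \overline{B_j'}$ and $\psi_{i,\delta}(x) \geq 5\eps\ln\delta$, then $|\psi_{i,\delta}(x) - \psi_{j,\delta}(x)| \leq C_1\eps$, where $C_1$ only depends on the atlas.
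\end{enumerate}
For the third one, the ball of radius $\delta$ in the chart $j$ lies between the balls of radii $\delta/a$ and $a\delta$ in the chart $i$, for a fixed $a$. The assumption gives $\nu_i(x,a\delta) \leq 6\eps$. Thus $|m_i(x,\delta) - m_j(x,\delta)| \leq C\eps$ and $\nu_j(x,\delta) \leq 6\eps$, and \eqref{EQ:BK} concludes.

\step{2}{The regularised maximum.}
Consider $g_i = \psi_{i,\delta} - (C_1 + 3)\eps\rho_i$ on $B_i'$ and $g_0 = \varphi + 3\eps\ln\delta$ on $U'$. For small $\eps$, we have $\chi_{g_i} \in \cD$. At a boundary point of its domain, each of these functions is smaller than another one by at least $3\eps$. On $\partial U'$, this follows from point 1. On $\partial B_i'$, it follows from point 3 if $\psi_{i,\delta} \geq 5\eps\ln\delta$. Otherwise the point lies in $U''$ by point 1, and $g_0$ is much larger than $g_i$. So the regularised maximum with parameter $\eps$ is smooth on $Y$. It equals $g_0$ near $E_0$ by point 2. We subtract $3\eps\ln\delta$ from it to get $\tilde\varphi$.
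\end{proof}

\subsection{Proof of Theorem \ref{THEI:Critere}}

We come back to $X$, with $\gamma$ elliptic and $\Omega$ convex.

\begin{proposition}\label{PRO:Nef}
    Assume that $\alpha + t[\omega]$ contains a sub-solution for all $t > 0$, and that $\int_Z \gamma \wedge e^\alpha > 0$ for all irreducible analytic $Z \subset X$. Then $\alpha$ contains a sub-solution.
\end{proposition}
\begin{proof}
We show by induction on $k = \dim Z$ that every compact analytic sub-set $Z \subset X$ has a neighbourhood on which there is a smooth $\varphi$ with $\chi_\varphi \in \Omega$. For $k = 0$, we take large multiples of $|z|^2$.

Let $1 \leq k < n$. Let $Z_0$ be the union of the singular locus of $Z$ and of its components of dimension less than $k$. Let $\pi : Y \to X$ be a resolution of the other components, with $Y$ K\"ahler, which is an isomorphism from $Y\backslash E_0$ onto $Z\backslash Z_0$, where $E_0 = \pi^{-1}(Z_0)$. The image of $d\pi$ is always a proper sub-space. By Corollary \ref{COR:Restriction} and Lemma \ref{LEM:Pull-back}, $\pi^*\gamma$ is elliptic and its admissible sets $\Upsilon^Y$ are convex. Moreover, $\pi^*\Omega \subset \overline{\Upsilon^Y}$, and $\pi^*\Omega \subset \Upsilon^Y$ outside $E_0$. Since $\pi^*\omega$ is bounded by a K\"ahler form of $Y$, Proposition \ref{PRO:Courant} applies to $\pi^*\alpha$ and $\cD = \Upsilon^Y$.

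Let $E$ be given by Lemma \ref{LEM:Recollement}. By induction, there is a function $\varphi_1$ near $Z_0 \cup \pi(E)$ with $\chi_{\varphi_1} \in \Omega$. We apply the lemma to $\pi^*\varphi_1$. The resulting function descends to $Z\backslash Z_0$. With a cut-off function, we extend it to a smooth function $\varphi_2$ near $Z$, equal to $\varphi_1$ near $Z_0$. Then $\chi_{\varphi_2}|_{T_xZ} \in \Upsilon_{T_xZ}$ for all $x \in Z\backslash Z_0$.

Let $\sigma = \sum_j \zeta_j\sum_l |g_{jl}|^2$, where $(\zeta_j)$ is a partition of unity and the $g_{jl}$ are local generators of the ideal of $Z$. At the points of $Z$, we have $\ddc\sigma \geq 0$, and the kernel of this form is $T_xZ$ when $x \notin Z_0$. Let $\varphi = \varphi_2 + t\sigma$. At the points of $Z$ near $Z_0$, we have $\chi_\varphi \geq \chi_{\varphi_1}$. On the remaining compact part of $Z$, point 2 of Corollary \ref{COR:Restriction} gives $\chi_\varphi \in \Upsilon$ for large $t$. So $\chi_\varphi \in \Omega$ on $Z$, hence near $Z$.

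For $k = n$, we apply Proposition \ref{PRO:Courant} and Lemma \ref{LEM:Recollement} to $Y = X$, $\cD = \Omega$ and $E_0 = \emptyset$. The function $\varphi$ near $E$ is given by the induction hypothesis.
\end{proof}

Assume point 1 of Theorem \ref{THEI:Critere}. Let $t_0$ be the infimum of the $t \geq 0$ such that $\alpha + t[\omega]$ contains a sub-solution. By Proposition \ref{PRO:Nef}, $\alpha + t_0[\omega]$ contains one. This is an open condition, so $t_0 = 0$, which proves point 2.

Conversely, let $\theta \in \alpha$ be a sub-solution. For $t \geq 0$, the form $\gamma \wedge e^{\theta + t\omega}$ is a positive volume form on the regular part of each $Z \neq X$, and $\cV(t) \geq \cV(0) > 0$. This is point 1. Point 3 and the last statements of the theorem follow from Theorem \ref{THE:Existence}, because nearby classes also contain sub-solutions.

Finally, if point 3 holds, there is a solution $u$ in $\alpha - \eps[\omega]$ for a small $\eps > 0$. Then $F_\Omega(\chi_u) \geq \eps$ in the viscosity sense, and Lemma \ref{LEM:Lissage} gives point 2.

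\section{Necessity of convexity}\label{SEC:Necessite}

\subsection{A point of strict non-convexity}

We use the notations of Section \ref{SEC:Geometrie}.

\begin{lemma}\label{LEM:Point non convexe}
    If $\gamma$ is elliptic and $\Omega$ is not convex, there are a hyperplane $V \subset W$, $A_0 \in \partial\Upsilon_V$ and $B \in \cH(V)$ such that
    $$
    dp_V(A_0) \neq 0, \qquad dp_V(A_0)B = 0, \qquad d^2p_V(A_0)(B,B) = 2.
    $$
\end{lemma}
\begin{proof}
By Corollary \ref{COR:Restriction}, there is $U \neq W$ such that $\Upsilon_U$ is not convex. We choose it of minimal dimension, so that $\Omega_U$ is convex. There is a segment $A(\tau)$ with end-points in $\Upsilon_U$ that leaves $\overline{\Upsilon_U}$. Let $\phi(\tau) = \sup\{t \mid A(\tau) - t\omega \in \Upsilon_U\}$. Where $\phi < 0$, the point $A(\tau) - \phi(\tau)\omega$ lies in $\Omega_U \cap \partial\Upsilon_U$. At such a point, $p_U = 0$ and $p_U' > 0$, so $\phi$ is smooth there. It vanishes at the ends of each component of $\{\phi < 0\}$, so $\phi''(\tau) > 0$ for some $\tau$ with $\phi(\tau) < 0$. Let $A_1 = A(\tau) - \phi(\tau)\omega$ and $B_1 = A'(\tau) - \phi'(\tau)\omega$. Differentiating $p_U(A(\tau) - \phi(\tau)\omega) = 0$ twice gives
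$$
dp_U(A_1)B_1 = 0, \qquad d^2p_U(A_1)(B_1,B_1) = \phi''(\tau)p_U'(A_1) > 0.
$$

Let $V$ be a hyperplane containing $U$ and $l = \dim V - \dim U$. When $\Lambda \to +\infty$, the polynomial $q_\Lambda(A) = \Lambda^{-l}p_V(A \oplus \Lambda\omega)$ on $\cH(U)$ tends to $p_U$. So $s \mapsto q_\Lambda(A_1 + s\omega)$ has a simple zero $s_\Lambda \to 0$ and is positive on $]s_\Lambda,1]$. By Lemma \ref{LEM:Extension}, $(A_1 + \omega) \oplus \Lambda\omega \in \Upsilon_V$. Hence $A_0 = (A_1 + s_\Lambda\omega) \oplus \Lambda\omega \in \partial\Upsilon_V$. For large $\Lambda$, we take for $B$ a multiple of $(B_1 + b_\Lambda\omega) \oplus 0$, where $b_\Lambda \to 0$ is chosen so that $dp_V(A_0)B = 0$.
\end{proof}

\subsection{Proof of Theorem \ref{THEI:Necessite}}

Let $\theta \in \alpha$ be admissible. We construct a function that is smooth and admissible outside a piece of real hypersurface $S$, and has a corner along $S$. The corner carries a negative mass, so the volume outside $S$ is larger than that of $\alpha$.

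Let $V$, $A_0$ and $B$ be given by Lemma \ref{LEM:Point non convexe} at $x_0$. Take coordinates $z = (z_1,z')$ centred at $x_0$ and orthonormal at this point, with $V = \ker dz_1$. We see $A_0$ and $B$ as constant forms in $z'$ and set $N = i\,dz_1 \wedge d\bar{z}_1$. The parameters $\delta$, $\Lambda$, $\eps$, $r$ and $\kappa$ are chosen in this order.

\step{1}{The model.}
Let $\Pi = \{\operatorname{Re}z_1 = 0, |z| \leq 1\}$. Choose a smooth function $k : \C^n \to [-2/3,1]$, equal to $1$ for $|z| \geq 1$, with $\int_\Pi (k + 1/3) < 0$. The operator $Q \mapsto dp_V(A_0)(\ddc Q|_V)$ is real, non-zero and has constant coefficients, so it has a real fundamental solution. Thus there is a smooth real function $Q$ whose image is $k$ on $\{|z| \leq 4\}$. For $|z| \leq 4$ and $|\tau| \leq 1$, let
$$
M(z,\tau) = A_0 + \delta\tau B + \delta^2\,\ddc Q(z), \qquad \textrm{so that} \qquad p_V(M) = \delta^2(k(z) + \tau^2) + \mathrm{O}(\delta^3).
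$$
Let $G$ be the compact set of those $(z,\tau)$ for which $|\tau| = 1$ or $|z| \geq 1$. On $G$, we have $k + \tau^2 \geq 1/3$. Since $dp_V(A_0) \neq 0$, the component $\Upsilon_V$ coincides with $\{p_V > 0\}$ near $A_0$. So we can fix $\delta > 0$ such that $M|_V \in \Upsilon_V$ on $G$ and
\begin{equation}\label{EQ:Masse negative}
    \int_\Pi\int_{-1}^1 p_V(M(z,\tau))\,d\tau\,dz < 0.
\end{equation}
By Corollary \ref{COR:Restriction}, we can then fix $\Lambda$ such that $\cK = \{M(z,\tau) + \Lambda N \mid (z,\tau) \in G\}$ is a compact sub-set of $\Upsilon_{x_0}$.

\step{2}{Two potentials.}
Let $Q_0(z)$ and $Q_1(z')$ be the Hermitian quadratic forms with $\theta(x_0) + \ddc Q_0 = A_0 + \Lambda N$ and $\ddc Q_1 = B$. We set
$$
w_* = Q_0(z) + \delta^2r^2Q(z/r), \qquad \rho = \operatorname{Re}z_1 + Q_1(z'), \qquad y = (\operatorname{Im}z_1,z').
$$
Then $(\rho,y)$ are real coordinates. Let $m : \R \to \R$ be smooth and convex with $m(s) = |s|$ for $|s| \geq 1$. For a smooth function $e(y) \geq 0$, let $\phi_e = \kappa e\,m(s)$ with $s = \rho/(\kappa e)$ where $e > 0$, and $\phi_e = |\rho|$ where $e = 0$. This function is continuous, satisfies $\phi_e \geq |\rho|$, and is smooth outside $\{\rho = e = 0\}$. Where $e > 0$,
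\begin{equation}\label{EQ:Hessienne phi}
    \ddc\phi_e = m'(s)B + \kappa(m(s) - sm'(s))\,\ddc e + \frac{m''(s)}{\kappa e}\,i\xi \wedge \bar\xi, \qquad \xi = \partial\rho - \kappa s\,\partial e.
\end{equation}
The last two terms vanish for $|s| \geq 1$.

Let $\lambda$ be a smooth plurisubharmonic function on $\C^n$ that is constant for $|z| \leq 2$, strictly plurisubharmonic for $3 \leq |z| \leq 4$ and equal to $\ln|z|^2$ for $|z| \geq 5$. Let $\zeta_0$ be a fixed cut-off function in the chart, equal to $1$ near $x_0$, and let
$$
b = \eps\,\zeta_0(z)\big(\lambda(z/r) + \ln r^2\big).
$$
For small $r$, we have $\ddc b \geq -C\eps\omega$ with $C$ independent of $r$. So we can fix $\eps > 0$ such that $\chi_b$ is admissible. Let $0 \leq \zeta \leq 1$ be a cut-off function equal to $1$ near $\{|z| \leq 3\}$ and supported in $\{|z| < 4\}$. Choose $e_0 \geq 0$ vanishing exactly on $\{|y| \leq r\}$, and $e_1 > 0$ equal to $e_0$ for $|y| \geq 3r/2$. We define
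$$
w_j = b + \zeta(z/r)(w_* + \delta\phi_{e_j}), \qquad j \in \{0,1\}.
$$
Then $w_1$ is smooth on $X$, and $w_0$ is continuous on $X$ and smooth outside $S = \{\rho = 0, |y| \leq r\}$.

\step{3}{The form $\chi_{w_0}$ lies in $\Upsilon$ outside $S$.}
We take $r$ small, and $\kappa$ small in terms of $r$. For $|z| \leq 3r$, we have $\ddc b \geq 0$, so \eqref{EQ:Hessienne phi} gives
$$
\chi_{w_0} \geq M(z/r,\tau) + \Lambda N - (Cr + C_r\kappa)\omega
$$
for some $\tau \in [-1,1]$. Moreover, $|\tau| < 1$ only where $e_0 > 0$, and this implies $|z| > r$. Thus $(z/r,\tau) \in G$. Since $\cK$ is compact, $\chi_{w_0} \in \Upsilon$ and $p(\chi_{w_0}) \geq c_1 > 0$ on $\{|z| \leq 3r\}\backslash S$. The same holds along $S$ for the smooth function $w_+ = b + w_* + \delta\rho$, which corresponds to $\tau = 1$.

For $3r \leq |z| \leq 4r$, the function $g = w_* + \delta\phi_{e_0}$ satisfies $|g| \leq Cr$, $|dg| \leq C$ and $\ddc g \geq -C\omega$. So $\ddc(\zeta(z/r)g) \geq -Cr^{-1}\omega$, whereas $\ddc b \geq c\,r^{-2}\omega$. Hence $\chi_{w_0} \in \Upsilon$ there too. Everywhere else, $w_0 = b$.

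\step{4}{The volume outside $S$.}
The functions $w_0$ and $w_1$ coincide outside a layer $\mathcal{N} = \{|y| \leq 3r/2, |\rho| \leq C_r\kappa\}$. This layer lies in $\{|z| < 2r\}$, where $b$ is constant and the cut-off equals $1$. In this step, the error terms depend on $r$. By \eqref{EQ:Rang 1} and \eqref{EQ:Hessienne phi}, at the points of $\mathcal{N}$ where $e_j > 0$,
$$
p(\chi_{w_j}) = \mathrm{O}(1) + \delta\,\frac{m''(s)}{\kappa e_j}\Big(|\partial\rho|^2\,p_{\ker\partial\rho}\big(\chi_{w_*} + \delta m'(s)B\big) + \mathrm{O}(\kappa)\Big).
$$
At the points of $\mathcal{N}\backslash S$ where $e_j = 0$, we have $p(\chi_{w_j}) = \mathrm{O}(1)$. Write $d\mu = J\,d\rho\,dy$. For a fixed $y$, we integrate in $\rho$ with the change of variables $\tau = m'(s)$. We obtain $\mathrm{O}(\kappa)$ if $e_j(y) = 0$, and $\sigma(y) + \mathrm{O}(\kappa)$ if $e_j(y) > 0$, uniformly in $y$. Here,
$$
\sigma(y) = \delta J|\partial\rho|^2\int_{-1}^1 p_{\ker\partial\rho}(\chi_{w_*} + \delta\tau B)\,d\tau,
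$$
evaluated at the point $(\rho,y) = (0,y)$. Since $w_1$ is smooth, $p(\chi_{w_1})$ has integral $\int_X \gamma \wedge e^\alpha$. Therefore,
$$
\int_{X\backslash S} p(\chi_{w_0})\,d\mu = \int_X \gamma \wedge e^\alpha - \int_{|y| \leq r} \sigma(y)\,dy + \mathrm{O}(\kappa).
$$
When $r \to 0$, the hyperplanes $\ker\partial\rho$ tend to $V$, on which $N$ vanishes. So $\sigma(ry)$ converges uniformly on $\Pi$ to a positive multiple of $\int_{-1}^1 p_V(M(y,\tau))\,d\tau$. By \eqref{EQ:Masse negative}, we can fix $r$ and then $\kappa$ such that
\begin{equation}\label{EQ:Exces}
    \int_{X\backslash S} p(\chi_{w_0})\,d\mu > \int_X \gamma \wedge e^\alpha > 0.
\end{equation}

\step{5}{Conclusion.}
The function equal to $p(\chi_{w_0})$ on $X\backslash S$ and to $c_1$ on $S$ is positive and lower semi-continuous. By \eqref{EQ:Exces}, there is a smooth $f > 0$, strictly smaller than this function, that satisfies \eqref{EQ:Volume}. Then $F_f(\chi_{w_0}) > 0$ on $X\backslash S$ and $F_f(\chi_{w_+}) > 0$ on $S$.

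Assume that $u$ is a viscosity super-solution of $F_f(x,\chi_u) = 0$, and let $x$ be a maximum point of $w_0 - u$. If $x \notin S$, then $w_0$ is smooth near $x$ and touches $u$ from below at $x$, up to a constant. If $x \in S$, the same holds for $w_+$, because $w_+ \leq w_0$ near $x$ with equality at $x$. In both cases, we get $F_f \leq 0$ at $x$ for this test function, which is a contradiction. This proves Theorem \ref{THEI:Necessite}.

\end{document}
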